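\documentclass{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\g}{\mathfrak g}
\newcommand{\cc}{\mathfrak c}
\newcommand{\vT}{\mathsf{vT}}
\newcommand{\Ar}{\vec{\mathcal A}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[The Goussarov--Polyak--Viro conjecture modulo $m$]{Circuit algebras, quantum invariants and the Goussarov--Polyak--Viro conjecture modulo $m$}
\author{Claude}
\date{Autonomous unpublished manuscript}

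\begin{document}

\begin{abstract}
Virtual tangles form a circuit algebra, whose augmentation ideal defines the finite type invariants of Goussarov, Polyak and Viro. These authors conjectured that every Vassiliev invariant of classical knots extends to such an invariant of long virtual knots. This paper proves the conjecture modulo every integer for the coefficients of all Reshetikhin--Turaev invariants of simple Lie algebras, and hence for all integer-valued Vassiliev invariants of degree at most twelve. The extensions are explicit Gauss diagram formulas. In general they do not lift to characteristic zero: a universal Lie algebra $3$-cocycle obstructs the HOMFLYPT polynomial from degree eight onwards.
\end{abstract}

\maketitle

\section{Introduction}

Circuit algebras are algebraic structures whose operations are indexed by wiring diagrams. In the oriented case they are the same as wheeled props \cite{DHR}, and Raynor \cite{Ray} has described them by a monad and a nerve theorem. Bar-Natan and Dancso \cite{BND} introduced them in order to study finite type invariants of virtual knotted objects. The basic example is the circuit algebra $\vT$ of virtual tangles, which is generated by two crossings subject to the Reidemeister moves.

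The powers of the augmentation ideal of $\Z[\vT]$ define the finite type invariants of Goussarov, Polyak and Viro \cite{GPV}. On classical knots these restrict to Vassiliev invariants. It is conjectured in \cite{GPV} that the restriction loses nothing: \emph{every Vassiliev invariant of classical knots extends to a finite type invariant of long virtual knots}. This would allow Vassiliev theory to be carried out inside a finitely presented circuit algebra, with no planarity conditions.

The conjecture has been verified in low degrees \cite{GPV,IKT} and for the Conway polynomial \cite{CKR}. The usual methods do not reach the Jones polynomial. The coefficients of Kauffman's extension of it are not of finite type \cite{Kau99,Chr}, and the known Gauss diagram formulas for the HOMFLYPT polynomial \cite{CP} are not, in general, invariants of virtual knots.

This paper proves the conjecture for quantum invariants over finite coefficient rings. By a \emph{quantum coefficient} we mean a Taylor coefficient at $q=1$ of the Reshetikhin--Turaev invariant of a simple Lie algebra and an irreducible representation (Section~\ref{ss quantum}).

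\begin{thm}[Theorem \ref{thm quantum}]\label{intro quantum}
Let $v$ be an integer-valued knot invariant that is a polynomial, with rational coefficients, in quantum coefficients. For every $m\ge1$, the reduction of $v$ modulo $m$ extends to a $\Z/m$-valued finite type invariant of long virtual knots.
\end{thm}

This covers the coefficients of the coloured Jones, HOMFLYPT and Kauffman polynomials, and every integer-valued Vassiliev invariant of degree at most $12$. In particular, finite type invariants of long virtual knots distinguish any two classical knots that these quantum invariants distinguish (Corollary~\ref{cor}).

Quantum invariants extend readily to Kauffman's \emph{rotational} virtual knots \cite{Kau15,Bro}, in which virtual curls may not be removed. Theorem~\ref{intro quantum} comes from the following general statement, which says that with finite coefficients this extra structure can always be discarded.

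\begin{thm}[Theorem \ref{thm extension}]\label{intro extension}
Let $A$ be an abelian group of finite exponent. An $A$-valued knot invariant extends to a finite type invariant of long virtual knots if and only if it extends to a rotational invariant of finite type.
\end{thm}

Neither theorem holds over $\Z$ or $\Q$.

\begin{thm}[Theorem \ref{thm sharp}]\label{intro sharp}
Let $N\ge3$ and $n\ge8$. The $n$th quantum coefficient of a nontrivial irreducible representation of $\mathfrak{sl}_N$ has no extension to a rational finite type invariant of long virtual knots, of any degree. The least degree of an extension modulo $m$ tends to infinity with $m$.
\end{thm}

So the HOMFLYPT polynomial satisfies the conjecture modulo every integer, although it violates it over the integers.

The idea behind Theorem~\ref{intro extension} is as follows. Whitney's formula \cite{Whi} computes the rotation numbers of a classical diagram from its Gauss diagram, and the same formula assigns numbers to any virtual diagram. These fail to add up correctly at a third Reidemeister move, and the error is the intersection number of two loops of the diagram. We discard every subdiagram whose loops have a nonzero intersection number modulo a large prime power. Invariance survives, because the cancellations at a Reidemeister move occur among subdiagrams whose loops span the same group. Finite type survives, because a periodic function with values in a $p$-group is a polynomial if its period is a power of $p$.

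Selecting crossings by homological data goes back to Turaev's coverings \cite{Tur} and Manturov's parity \cite{Man}, and parity has been used in Gauss diagram formulas by Chrisman and Manturov \cite{CM}. Here the selection is applied to whole subdiagrams. Our treatment of rotation numbers is close to that of Bar-Natan and van der Veen \cite{BV}.

For Theorem~\ref{intro sharp}, the starting point is that a simple Lie algebra has no quasitriangular $r$-matrix $r'\otimes r''$ with $[r',r'']=0$, since its Cartan $3$-form would then be a boundary. To turn this into a statement about long knots, we construct a $3$-cocycle out of \emph{connected} Jacobi diagrams. The construction was suggested by Vogel's universal formulas \cite{Vog}, and uses his algebra $\Lambda$. To pass from diagrams to knots we use a Kontsevich integral for virtual tangles. This is built from the Etingof--Kazhdan twist \cite{EK} in \v Severa's form \cite{Sev}, along lines proposed in \cite[Section~3.5]{Oht} and \cite{BHLR}.

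\subsection{Details and overview}
Section~\ref{sec ft} recalls finite type invariants and some facts on polynomial functions. Section~\ref{sec rot} compares rotation numbers with intersection numbers, and Section~\ref{sec ext} proves Theorems~\ref{intro quantum} and~\ref{intro extension}. These three sections are elementary and independent of the rest. The $3$-cocycle is constructed in Section~\ref{sec cocycle}, and Theorem~\ref{intro sharp} is proved in Section~\ref{sec sharp}. We do not prove the conjecture modulo $m$ for arbitrary Vassiliev invariants, and we do not decide whether the Jones polynomial extends over $\Z$ (see Remark~\ref{rmk open}).

\section{Virtual tangles and finite type invariants}\label{sec ft}

\subsection{Long virtual knots}
Let $\vT$ be the oriented circuit algebra generated by a positive and a negative crossing, subject to the oriented Reidemeister moves. A \emph{long virtual knot} is an element whose skeleton is a single interval.

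It is represented by a \emph{planar diagram}: a generic immersion $\gamma\colon\R\to\R^2$ that is the upward vertical line outside a compact set, each double point being a real or a virtual crossing. The \emph{Gauss diagram} $G$ records the real crossings as signed arrows on $\R$. We identify $G$ with its set of arrows. Deleting an arrow corresponds to making a crossing virtual.

A function of Gauss diagrams is an invariant of long virtual knots precisely when it is unchanged by Reidemeister moves of planar diagrams. Such a move always takes place in a disc that contains no virtual crossing.

Let $\mathcal I\subset\Z[\vT]$ be the ideal generated by the differences between a real and a virtual crossing. For $\epsilon\in\{0,1\}^G$, let $G_\epsilon$ consist of the arrows $e$ with $\epsilon_e=1$. A function from $\{0,1\}^G$ to an abelian group has \emph{degree at most $d$} if it is a sum of terms $a_T\prod_{e\in T}\epsilon_e$ with $|T|\le d$.

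\begin{defn}[\cite{GPV}]
An invariant $v$ of long virtual knots has \emph{degree at most $d$} if it vanishes on $\mathcal I^{d+1}$. Equivalently, $\epsilon\mapsto v(G_\epsilon)$ has degree at most $d$ for every $G$. It is of \emph{finite type} if this holds for some $d$.
\end{defn}

\subsection{Polynomial functions}
A function $\Z^s\to A$ is \emph{polynomial} if it is a finite sum of terms $a\prod_i\binom{y_i}{j_i}$ with $a\in A$.

\begin{lem}\label{lem poly}
Let $p$ be a prime and let $A$ be annihilated by $p^k$.
\begin{enumerate}
\item A function $f\colon\Z^s\to A$ is polynomial if and only if it has period $\ell$ in each variable, for some power $\ell$ of $p$.
\item If so, and if $y_1,\dots,y_s\colon\{0,1\}^G\to\Z$ have degree at most $d$, then $f(y_1,\dots,y_s)$ has degree at most $sk\ell d$.
\item Any $A$-valued function of finitely many $\Z/p^j$-valued finite type invariants is of finite type.
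\end{enumerate}
\end{lem}

\begin{proof}
If $p^k$ divides $\binom\ell i$ for $1\le i\le j$, then $\binom yj$ has period $\ell$ modulo $p^k$. This holds for all large powers $\ell$ of $p$. Conversely, let $S$ be the shift in one variable. Since $(S-1)^\ell\equiv S^\ell-1$ modulo $p$, the operator $(S-1)^{k\ell}$ kills every $A$-valued function of period $\ell$. Newton's formula then expresses $f$ as a polynomial with all $j_i<k\ell$. This proves (1).

The function $\binom{y_i}{j}$ is integer-valued and has degree at most $jd$ over $\Q$. Its coefficients are iterated differences of its values, so they are integers. This gives (2). For (3), lift the invariants on each cube $\{0,1\}^G$ to integer-valued functions of the same degree, and apply (2).
\end{proof}

\section{Rotation numbers and intersection numbers}\label{sec rot}

This section attaches two kinds of integers to a Gauss diagram, and describes each in terms of the virtual crossings of a planar diagram.

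Fix a planar diagram. A double point $e$ has parameters $a_e<b_e$. Put $I_e=(a_e,b_e)$ and $I^-_e=(-\infty,a_e)$, and let $\eta(e)=\pm1$ be the orientation of the frame $(\dot\gamma(a_e),\dot\gamma(b_e))$. For a real crossing, $\eta(e)$ is determined by the sign and direction of its arrow. For intervals $I,J$, put
\[N(I,J)=\sum_{e\,:\,a_e\in I,\ b_e\in J}\eta(e)=N^{\rm re}(I,J)+N^{\rm vi}(I,J),\]
where the two summands count real and virtual crossings respectively.

Let $\theta(t)$ be the angle of the tangent, measured continuously in full turns, with $\theta(-\infty)=0$. For a real crossing $c$, let $\rot(c)$ be the integer nearest to $\theta(b_c)-\theta(a_c)$. Put $\rot(\infty)=\theta(+\infty)$.

\begin{lem}\label{lem whitney}
$\rot(\infty)=-N(\R,\R)$, and $\rot(c)=-\eta(c)-N(I_c,I_c)-2N(I_c^-,I_c)$.
\end{lem}

\begin{proof}
The first equation is Whitney's formula \cite{Whi} for long curves. For the second, round the corner of the loop $\gamma|_{I_c}$ and base it there. This closed curve has rotation number $\rot(c)$. Whitney's formula gives $\rot(c)=2i-N(I_c,I_c)$, where $i$ is the mean of its winding numbers about the two regions adjacent to the base point.

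The arc $\gamma|_{I_c^-}$ comes from infinity and ends in one of these regions, which therefore has winding number $-N(I_c^-,I_c)$. That region is to the right of the loop if $\eta(c)=-1$, and to the left otherwise. Hence $i=-N(I_c^-,I_c)-\eta(c)/2$.
\end{proof}

\begin{defn}
The \emph{Whitney labels} of a Gauss diagram $G$ are
\[\rho_G(c)=-\eta(c)-N^{\rm re}(I_c,I_c)-2N^{\rm re}(I_c^-,I_c),\qquad\rho_G(\infty)=-N^{\rm re}(\R,\R).\]
The \emph{intersection number} of $c,d\in G$ is $\omega_G(c,d)=N^{\rm vi}(I_c,I_d)-N^{\rm vi}(I_d,I_c)$.
\end{defn}

By Lemma~\ref{lem whitney}, every planar diagram with Gauss diagram $G$ satisfies
\begin{equation}\label{eq sigma}
\begin{gathered}
\rho_G=\rot+\,\sigma,\qquad\text{where}\\
\sigma(c)=N^{\rm vi}(I_c,I_c)+2N^{\rm vi}(I_c^-,I_c),\qquad\sigma(\infty)=N^{\rm vi}(\R,\R).
\end{gathered}
\end{equation}

\begin{lem}\label{lem linear}
The number $\omega_G(c,d)$ depends only on $G$. For subdiagrams $G_\epsilon$ that contain the arrows concerned, $\omega_{G_\epsilon}(c,d)$, $\rho_{G_\epsilon}(c)$ and $\rho_{G_\epsilon}(\infty)$ are given by integer-valued functions of $\epsilon$ of degree at most one.
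\end{lem}

\begin{proof}
For $\rho$ this is the definition. Let $c\neq d$, and push the loop $\gamma|_{I_d}$ slightly to its left. Its algebraic intersection number with the loop $\gamma|_{I_c}$ is zero, since both are closed curves in the plane.

A double point $e\ne c,d$ contributes to this number exactly what it contributes to $N(I_c,I_d)-N(I_d,I_c)$. The contributions at $c$ and $d$ depend only on $\eta(c)$, $\eta(d)$ and the order of the four parameters. So $-\omega_G(c,d)$ is a constant determined by these two arrows, plus one term for each other real crossing.
\end{proof}

Now consider a Reidemeister move in a disc $B$. The disc meets the curve in at most three parameter intervals $B_1<B_2<B_3$. We give the diagrams before and after the move the same parametrisation outside $B$.

\begin{lem}\label{lem moves}
The values of $\sigma$ and $\omega$ on crossings common to both diagrams, and $\sigma(\infty)$, are unchanged by the move. Moreover:
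\begin{enumerate}
\item the crossing $c$ of a first move has $\omega(c,-)=0$ and $\sigma(c)=0$;
\item the crossings $c,c'$ of a second move have $\omega(c,-)=\omega(c',-)$ and $\sigma(c)=\sigma(c')$;
\item if $c_{ij}$ is the crossing of $B_i$ with $B_j$ in a third move, then
\begin{gather*}
\omega(c_{13},-)=\omega(c_{12},-)+\omega(c_{23},-),\\
\sigma(c_{12})+\sigma(c_{23})-\sigma(c_{13})=\omega(c_{12},c_{23}).
\end{gather*}
\end{enumerate}
\end{lem}

\begin{proof}
No virtual crossing has a parameter in any $B_i$. So $\sigma$ and $\omega$ do not see the position of an endpoint within $B_i$. This proves everything except the last equation.

For that, let $J_0,J_1,J_2$ be the intervals before $B_1$, between $B_1$ and $B_2$, and between $B_2$ and $B_3$. Write $n_{ij}=N^{\rm vi}(J_i,J_j)$, which is zero for $i>j$. Then
\begin{gather*}
\sigma(c_{12})=n_{11}+2n_{01},\qquad\sigma(c_{23})=n_{22}+2n_{02}+2n_{12},\\
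\sigma(c_{13})=n_{11}+n_{22}+n_{12}+2n_{01}+2n_{02},
\end{gather*}
and $\omega(c_{12},c_{23})=n_{12}$.
\end{proof}

\section{Extension modulo $m$}\label{sec ext}

\subsection{Rotational invariants}
A \emph{labelling} of $G$ is a function $\rho\colon G\sqcup\{\infty\}\to\Z$. Labellings restrict to subdiagrams, and every planar diagram determines the labelling $\rot$. Making a real crossing virtual does not change the remaining values of $\rot$.

\begin{defn}
A function $u$ from labelled Gauss diagrams to $A$ is a \emph{rotational invariant} if $u(G,\rot)$ is unchanged by Reidemeister moves of planar diagrams. Put
\[w(T,\rho)=\sum_{T'\subset T}(-1)^{|T\setminus T'|}u(T',\rho),\qquad\text{so that}\qquad u(G,\rho)=\sum_{T\subset G}w(T,\rho).\]
Then $u$ is of \emph{finite type} if each $w(T,-)$ is polynomial in the labels and, for some $n$, it vanishes whenever $|T|>n$. The value of $u$ on a classical knot is $u(G,\rot)$, for any diagram without virtual crossings.
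\end{defn}

\subsection{The extension theorem}
Suppose that $p^kA=0$, and let $u$ be a rotational invariant of finite type. Only finitely many of the functions $w(T,-)$ are nonzero. By Lemma~\ref{lem poly}, they have a common period $\ell$ that is a power of $p$.

\begin{defn}
A subdiagram $T\subset G$ is \emph{isotropic} if $\omega_G(c,d)\equiv0\pmod\ell$ for all $c,d\in T$. Put
\begin{equation}\label{eq formula}
\tilde u(G)=\sum_{T\subset G\ \mathrm{isotropic}}w(T,\rho_G).
\end{equation}
\end{defn}

Both the labels and the intersection numbers in \eqref{eq formula} are computed in the whole diagram $G$.

\begin{prop}\label{prop invariant}
The function $\tilde u$ is an invariant of long virtual knots.
\end{prop}

\begin{proof}
Let planar diagrams with Gauss diagrams $G_1,G_2$ differ by a Reidemeister move in a disc $B$. Write $G_i=S\sqcup L_i$, where $L_i$ consists of the crossings inside $B$. Fix $T\subset S$.

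For each $T'\subset T$, make the crossings in $S\setminus T'$ virtual. Invariance of $u$ gives $u(T'\cup L_1,\rot_1)=u(T'\cup L_2,\rot_2)$. The alternating sum over $T'$ is
\begin{equation}\label{eq local}
\sum_{E\subset L_1}w(T\cup E,\rot_1)=\sum_{E\subset L_2}w(T\cup E,\rot_2).
\end{equation}
Divide the subsets $E$ on both sides into \emph{blocks}, as follows.
\begin{itemize}
\item For a first move there is a single block.
\item For a second move the blocks are $E=\emptyset$ and $E\ne\emptyset$.
\item For a third move the blocks are $E=\emptyset$, each of the three singletons, and $|E|\ge2$.
\end{itemize}
Second and third moves are regular homotopies, so they preserve $\rot$ on the crossings that persist and on $\infty$. Hence each block other than the last consists of one labelled diagram appearing on both sides. It follows that \eqref{eq local} holds block by block.

By Lemma~\ref{lem moves}, the functionals $\omega(c,-)$, for $c\in T\cup E$, span the same group for all $E$ in one block, on either side. Since $\omega$ is skew, the subdiagrams $T\cup E$ of a block are either all isotropic or all non-isotropic. It remains to show that, for an isotropic block, \eqref{eq local} still holds when $\rot_i$ is replaced by $\rho_{G_i}=\rot_i+\sigma$. For the blocks with one term on each side this is clear. So consider the last block.

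Insert virtual curls outside $B$, in the same way in both planar diagrams. The new diagrams still differ by the move, so they too satisfy \eqref{eq local} block by block. The effect of the curls is to add
\[\beta(b_c)-\beta(a_c)\ \text{ to }\rot_i(c),\qquad\beta(+\infty)-\beta(-\infty)\ \text{ to }\rot_i(\infty),\]
where $\beta$ is an arbitrary integer step function that is constant on each interval $B_j$. The values of $\beta$ at the ends of the arrows of $T$, on the intervals $B_j$, and at $\pm\infty$ may be chosen independently.

We can therefore make the added amounts congruent modulo $\ell$ to the values of $\sigma$ for the original diagrams, on all of $T\cup L_1\cup L_2\cup\{\infty\}$, provided that
\[\sigma(c)\equiv0,\qquad\sigma(c)\equiv\sigma(c'),\qquad\text{or}\qquad\sigma(c_{13})\equiv\sigma(c_{12})+\sigma(c_{23})\]
for a first, second or third move respectively. The first two conditions hold by Lemma~\ref{lem moves}. By the same lemma, the third says that $\omega(c_{12},c_{23})\equiv0$, and this holds because the block is isotropic.

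Since $w$ has period $\ell$, the required identity follows. Summing over blocks and over $T$ gives $\tilde u(G_1)=\tilde u(G_2)$.
\end{proof}

\begin{thm}\label{thm extension}
Let $A$ have finite exponent. An $A$-valued invariant of classical knots extends to a finite type invariant of long virtual knots if and only if it extends to a rotational invariant of finite type.
\end{thm}

\begin{proof}
A finite type invariant of long virtual knots is a rotational invariant of finite type that ignores the labels. For the converse, split $A$ into primary components, and so assume that $p^kA=0$. Let $u$ be a rotational extension and form $\tilde u$.

A diagram without virtual crossings has $\omega=0$ and $\rho_G=\rot$. So $\tilde u$ agrees with $u$ on classical knots. For any $G$,
\[\tilde u(G_\epsilon)=\sum_{T\subset G,\ |T|\le n}\Big(\prod_{e\in T}\epsilon_e\Big)\,f_T\big(\rho_{G_\epsilon}(c),\rho_{G_\epsilon}(\infty),\omega_{G_\epsilon}(c,d)\big)_{c,d\in T},\]
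where $f_T$ is $w(T,-)$ multiplied by the indicator function of isotropy. This is a function of at most $\binom{n+1}2+1$ integers, of period $\ell$ in each. By Lemmas~\ref{lem linear} and~\ref{lem poly}, $\tilde u$ has degree at most
\[n+\Big(\tbinom{n+1}2+1\Big)k\ell.\qedhere\]
\end{proof}

\subsection{Quantum invariants}\label{ss quantum}
Fix a simple Lie algebra and an irreducible representation, and let $q$ be a suitable root of the quantum parameter. The corresponding module over the quantum group has a lattice $V$ that is free over $\Z[q^{\pm1}]$ and is preserved by the $R$-matrix, the pivotal element $\kappa$ and their inverses \cite{Lus}. The ribbon element acts by a power of $q$, and we rescale $R$ by this power so that real curls act trivially. Then
\[R\equiv1,\quad\kappa\equiv1\pmod{q-1},\qquad[\kappa\otimes\kappa,R]=0.\]
The Reshetikhin--Turaev invariant \cite{RT} of a long knot $K$ is a scalar $J(K)\in\Z[q^{\pm1}]$. Its \emph{quantum coefficients} are the integers $j_n(K)$ defined by $J(K)=\sum_nj_n(K)(q-1)^n$.

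\begin{prop}\label{prop rotational}
Each $j_n$ extends to an integer-valued rotational invariant of finite type.
\end{prop}

\begin{proof}
Following \cite{Kau15,Bro}, evaluate a planar diagram by the Reshetikhin--Turaev rules, with the flip of $V\otimes V$ at virtual crossings. The result $U\in\operatorname{End}V$ is invariant under planar isotopy and Reidemeister moves, and is $J\cdot\mathrm{id}$ on classical diagrams.

Arrange that both strands point upwards at each real crossing. Then $U$ is the product along the curve of the legs of the tensors $R^{\pm1}$, with a factor $\kappa^j$ for each arc that makes $j$ turns. Move the powers of $\kappa$ to the end, using $[\kappa\otimes\kappa,R]=0$. This expresses $U$ as $\kappa^{\rot(\infty)}$ times a contraction of tensors $R_c$, where $R_c$ is $R^{\pm1}$ with its later leg conjugated by $\kappa^{\rot(c)}$.

This formula defines $U$ on all labelled Gauss diagrams. The alternating sum over subdiagrams of $T$ replaces each $R_c$ by $R_c-1$, so it is divisible by $(q-1)^{|T|}$. Modulo $(q-1)^{n+1}$, the matrix $\kappa^y=\sum_i\binom yi(\kappa-1)^i$ is polynomial in $y$. So the coefficient of $(q-1)^n$ in a diagonal entry of $U$ is the required extension.
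\end{proof}

\begin{thm}\label{thm quantum}
Let $v$ be an integer-valued knot invariant that is a polynomial over $\Q$ in quantum coefficients, possibly of several Lie algebras and representations. For every $m\ge1$, the invariant $v\bmod m$ extends to a $\Z/m$-valued finite type invariant of long virtual knots.
\end{thm}

\begin{proof}
We may assume that $m=p^k$. Write $ev=f(v_1,\dots,v_s)$, where $e$ is a positive integer, $f$ is an integer polynomial and the $v_i$ are quantum coefficients. Let $p^\nu$ be the largest power of $p$ dividing $e$. Then $v\bmod p^k$ is a function of the $v_i\bmod p^{k+\nu}$. These extend by Proposition~\ref{prop rotational} and Theorem~\ref{thm extension}. Extend the function arbitrarily to all of $(\Z/p^{k+\nu})^s$, and apply Lemma~\ref{lem poly}(3).
\end{proof}

\begin{cor}\label{cor}
\begin{enumerate}
\item Every integer-valued Vassiliev invariant of degree at most $12$ extends, modulo every integer, to a finite type invariant of long virtual knots.
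\item Fix a prime $p$. If two classical knots have the same $\Z/p^k$-valued finite type invariants as long virtual knots, for all $k$, then they have the same Reshetikhin--Turaev invariants for all simple Lie algebras and representations.
\end{enumerate}
\end{cor}

\begin{proof}
By Kneissler's computation \cite{Kne}, all rational weight systems of degree at most $12$ come from representations of the Lie algebras $\mathfrak{gl}_N$ and $\mathfrak{so}_N$. These are the weight systems of quantum coefficients \cite{LM}, so (1) follows by induction on the degree. In (2), the quantum coefficients of the two knots agree modulo every $p^k$.
\end{proof}

\section{A universal $3$-cocycle}\label{sec cocycle}

The rest of the paper concerns the failure of Theorem~\ref{thm quantum} in characteristic zero. All coefficients are now rational. This section constructs a combination of connected Jacobi diagrams that satisfies the Chevalley--Eilenberg cocycle condition.

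\subsection{Curvature tensors}
We write a combination of Jacobi diagrams as the multilinear form that it defines on a metrised Lie algebra. Here $\hat p=\operatorname{ad}p$, and traces and sums over an orthonormal basis denote gluing of legs. Until Section~\ref{ss value}, every identity is a consequence of the AS and IHX relations. In particular, every diagram is invariant under the adjoint action.

We use one result of Vogel \cite{Vog}. Let $\Gamma$ be an antisymmetric combination of connected diagrams with three legs. Substituting $\Gamma$ for a trivalent vertex of a connected diagram $A$ gives an element $\Gamma\cdot A$ that is independent of the vertex and well defined modulo AS and IHX. As a special case, the Casimir $\sum\hat e_i\hat e_i$ has the same effect on every edge of a connected diagram. We denote this effect by $h$.

\begin{defn}
A \emph{curvature tensor} is a combination $A(p,q,r,s)$ of connected diagrams that is antisymmetric in $(p,q)$ and in $(r,s)$, symmetric under exchange of these pairs, and has zero cyclic sum over $q,r,s$. Define operators $D(p,q)$, and a form $\Gamma$, by
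\[\ip u{D(p,q)v}=A(u,p,q,v),\qquad\Gamma(p,q,r)=\tr\big(D(p,q)\hat r\big).\]
\end{defn}

The transpose of $D(p,q)$ is $D(q,p)$, and invariance gives $[\hat z,D(p,q)]=D([z,p],q)+D(p,[z,q])$.

\begin{lem}\label{lem curv}
The form $\Gamma$ is antisymmetric, and
\begin{gather}
\operatorname{ad}\big(D(p,q)r\big)=D(p,q)\hat r-D(p,r)\hat q-D(q,r)\hat p+D(r,q)\hat p,\label{eq hat}\\
D(p,q)\hat r+D(r,q)\hat p=\hat pD(q,r)+\hat rD(q,p).\label{eq pal}
\end{gather}
\end{lem}

\begin{proof}
Equation \eqref{eq hat} is the invariance of $A(u,p,q,r)$ under a fifth variable $v$, written as an operator acting on $v$. The cyclic identity is used to rewrite the term containing $[v,p]$.

Let $\Theta(p,q,r)$ be the left side of \eqref{eq pal} minus the right side. It is symmetric in $p,r$. The left side of \eqref{eq hat} is a skew operator, so adding \eqref{eq hat} to its transpose gives $\Theta(p,q,r)=\Theta(p,r,q)$. Thus $\Theta$ is totally symmetric. Since $\Theta(x,x,x)=2[D(x,x),\hat x]=0$, it vanishes.

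Transposition shows that $\Gamma$ is antisymmetric in $p,q$. The trace of \eqref{eq pal} then shows that it is antisymmetric in $p,r$.
\end{proof}

To symmetrise or antisymmetrise legs, we insert an even variable $x$ or an odd variable $a$ (one with Grassmann coefficients), and follow the Koszul sign rule. Put
\[b=\tfrac12[a,a],\quad y=[x,a],\quad z=[x,b]=[a,y],\quad\xi=\hat x,\quad\alpha=\hat a,\]
so that $\hat b=\alpha^2$ and $[a,b]=0$. The Chevalley--Eilenberg differential is the odd derivation $d$ with $da=b$ and $dx=0$. For operators we write $[X,Y]=XY-YX$ and $\{X,Y\}=XY+YX$, regardless of parity. Let
\begin{gather*}
C=D(a,a),\qquad M=D(x,a),\qquad\bar M=D(a,x),\\
U=D(x,b),\qquad\bar U=D(b,x),\qquad E=D(a,b),\qquad\bar E=D(b,a).
\end{gather*}
Invariance gives $dC=\bar E-E=\frac12[\alpha,C]$ and $[\alpha^2,C]=0$.

\begin{lem}\label{lem criterion}
Put $\cc_A=\ip x{(E+\frac12\alpha C)x}$ and $\tau_A=A(z,a,a,x)$. Then $d\cc_A=\frac32\tau_A$.
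\end{lem}

\begin{proof}
Equation \eqref{eq pal} at $(b,a,a)$ reads $\bar E\alpha+\alpha E=2\alpha^2C$. Invariance gives $\{\alpha,E\}=2D(b,b)$. Therefore
\[dE=D(b,b)=\tfrac54\alpha^2C-\tfrac14\alpha C\alpha.\]
Also $d(\alpha C)=\frac12(\alpha^2C+\alpha C\alpha)$. Hence $d\cc_A=\frac32\ip x{\alpha^2Cx}=\frac32\ip z{Cx}$.
\end{proof}

\subsection{A quadratic identity}
Let $Q(p,q,r,s)=\tr\big(D(p,q)D(r,s)\big)$. This is invariant under the Klein four-group. If $\tr(C^2)=0$, then its total antisymmetrisation vanishes. In that case
\[A^-=Q(p,q,r,s)-Q(p,q,s,r)\quad\text{and}\quad A^\#=Q(p,r,q,s)-Q(p,s,q,r)\]
are curvature tensors.

\begin{prop}\label{prop quadratic}
Suppose that $\tr(C^2)=0$, and put $A^*=4\,\Gamma\cdot A-4A^-+A^\#$. Then $\tau_{A^*}=0$.
\end{prop}

\begin{proof}
Put $Q_1=Q(z,x,a,a)$, $Q_2=Q(z,a,x,a)$ and $Q_3=Q(z,a,a,x)$. The hypothesis gives $Q_1=Q_2-Q_3$. Hence $\tau_{A^-}=Q_3-Q_2$ and $\tau_{A^\#}=-Q_3-Q_1=-Q_2$. So we must prove that
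\begin{equation}\label{eq goal}
\Gamma\cdot\tau_A=Q_3-\tfrac34Q_2.
\end{equation}

\emph{Operator identities.} Put $F=M-\bar M$ and $K=U-\bar U$. Equation \eqref{eq pal} at $(x,a,x)$, $(x,a,a)$ and $(b,x,a)$ gives
\begin{equation}\label{eq ops}
M\xi=\xi\bar M,\qquad M\alpha+\alpha\bar M=\{\xi,C\},\qquad\bar U\alpha-\alpha U=\alpha^2M-\bar M\alpha^2.
\end{equation}
Invariance gives the first of the next two identities. The second is the polarisation of $[\alpha^2,C]=0$:
\begin{equation}\label{eq K}
2K=\{\alpha,F\}+[\xi,C],\qquad[\xi\alpha-\alpha\xi,\,C]+[\alpha^2,F]=0.
\end{equation}
Apply $d$ to the second equation of \eqref{eq ops} and subtract the third. The left side becomes $\{\alpha,K\}$, and eliminating $K$ gives
\begin{equation}\label{eq long}
\{\alpha,\{\alpha,F\}\}+\{\alpha,[\xi,C]\}=2[M+\bar M,\alpha^2]+\{\xi,[\alpha,C]\}.
\end{equation}

\emph{Trace identities.} Write
\begin{align*}
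r_0&=\tr(MM\alpha^2),&r_1&=\tr(M\bar M\alpha^2),&r_2&=\tr(\bar MM\alpha^2),\\
o_1&=\tr(CM\xi\alpha),&o_2&=\tr(CM\alpha\xi),&o_3&=\tr(C\xi M\alpha),\\
o_4&=\tr(C\alpha M\xi),&o_5&=\tr(C\xi\alpha M),&o_6&=\tr(C\alpha\xi M),
\end{align*}
and $s=\tr(M\alpha M\alpha)$. In these traces, moving an odd letter from one end to the other changes the sign. Transposition shows that $\tr(M\alpha\bar M\alpha)=0$, and that each $o_i$ is unchanged on reversing its word and replacing $M$ by $\bar M$. In particular, $M\xi=\xi\bar M$ gives $o_1=o_4$.

Multiply the second equation of \eqref{eq ops} on the right by $M\alpha$, and then by $\alpha M$. Multiply the second equation of \eqref{eq K} on the right by $M$. The three traces give
\begin{equation}\label{eq traces}
s=r_2+o_2+o_3,\qquad o_4+o_5=-r_0,\qquad o_2+o_6=r_1+r_2-3r_0.
\end{equation}
Similarly, \eqref{eq long} multiplied on the right by $M$ has trace
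\[r_1-r_2-2s-o_2+o_3+o_4-o_5=-4r_0-2r_1-2r_2-o_3-2o_4-o_6.\]
Eliminating $s$, $o_5$ and $o_6$ by \eqref{eq traces} leaves
\begin{equation}\label{eq o2}
o_2=o_4+r_1+\tfrac12r_0.
\end{equation}

\emph{The terms of \eqref{eq goal}.} By invariance, $D(z,a)=-[\alpha^2,M]$. So $Q_2=-2r_0$ and $Q_3=-r_1-r_2$. Applying $d$ to $M\xi=\xi\bar M$ gives $U\xi=\xi\bar U$, whence $D(z,x)=[\xi,\bar U]=K\xi$. Put $\delta=\tr(C^2\xi^2)-\tr(C\xi C\xi)$. Then \eqref{eq K} gives
\[Q_1=\tr(CK\xi)=\tfrac12(o_2-o_3+o_4-o_5-\delta).\]
By \eqref{eq hat}, the operator $Y=\operatorname{ad}(Cx)$ equals $C\xi-M\alpha$. Now
\[\tau_A=\tfrac12\ip{[a,a]}{[Cx,x]}=\ip{[x,a]}{[a,Cx]}.\]
Substitute $\Gamma$ for the vertex $[a,a]$ in the first expression, and for the vertex $[x,a]$ in the second. This gives
\begin{align*}
\Gamma\cdot\tau_A&=\tfrac12\tr\big(C[Y,\xi]\big)=\tfrac12(\delta-o_2+o_3),\\
\Gamma\cdot\tau_A&=\tr\big(M[\alpha,Y]\big)=o_3-s+o_5+r_0=-r_2-o_2-o_4.
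\end{align*}
The first line and \eqref{eq traces} give $\Gamma\cdot\tau_A+Q_1=o_4+\frac12r_0$. The second line and \eqref{eq o2} give $\Gamma\cdot\tau_A=Q_3-\frac12r_0-2o_4$. Hence
\[3\,\Gamma\cdot\tau_A+2Q_1=Q_3+\tfrac12r_0=Q_3-\tfrac14Q_2.\]
Since $Q_1=Q_2-Q_3$, this is \eqref{eq goal}.
\end{proof}

\subsection{The cocycle}
Let $W(p,q,r,s)$ be the symmetrisation of $\tr(\hat p\hat q\hat r\hat s)$, and put $B(p,q;r,s)=\sum_iW(p,q,[e_i,r],[e_i,s])$. Invariance of $W$ gives
\begin{equation}\label{eq B}
\begin{gathered}
B(p,q;r,s)=B(r,s;p,q),\\
B(p,q;r,s)+B(p,r;q,s)+B(p,s;q,r)=-hW(p,q,r,s).
\end{gathered}
\end{equation}
So $X(p,q,r,s)=B(p,r;q,s)-B(p,s;q,r)$ is a curvature tensor. Its diagrams have two loops.

\begin{lem}\label{lem pont}
For $A=X$, we have $\tr(C^2)=0$.
\end{lem}

\begin{proof}
Expand one of the two factors $C$, and let $u,v$ run over an orthonormal basis. This gives $\tr(C^2)=\pm\sum W(a,v,[e_i,a],[e_i,u])\ip u{Cv}$. Up to sign, this is the contraction of $W(a,-,-,-)$ with the cubic form $P=X([x,y],a,a,x)$ in $x$.

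Put $P'=X(z,x,a,x)$ and $P''=X(y,a,y,x)$. The symmetries of $X$ give $X(y,y,a,x)=-2P''$ and $X(y,x,a,y)=P''$. Invariance of $X(y,a,a,x)$ under $x$ then gives $P=P''$. Invariance of $X(b,x,a,x)$ under $x$ gives $X(y,x,b,x)=-P'$. Finally, invariance of $X(y,x,a,x)$ under $a$ reads
\[P'+X(y,y,a,x)-2X(y,x,b,x)-X(y,x,a,y)=0,\]
so $P'=P''$. Thus $P=P'=-\ip x{[b,D(x,x)a]}$, and
\begin{gather*}
\tr(C^2)=\pm\sum_iT(a,[b,e_i];e_i,a),\\
\text{where}\quad T(p,p';q,q')=\sum_{u,v}W(p,p',u,v)X(q,u,v,q').
\end{gather*}
By \eqref{eq B}, the symmetrisation of $X(q,u,v,q')$ in $u,v$ is $-\frac12hW(q,q',u,v)-\frac32B(q,q';u,v)$. It follows that $T$ is symmetric within each pair and under exchange of the pairs. So $T(p,r;q,s)-T(p,s;q,r)$ is a curvature tensor.

If $\Gamma'$ is the associated form, then $\tr(C^2)=\pm\Gamma'(a,a,b)$. By Lemma~\ref{lem curv}, $\Gamma'$ is antisymmetric. Invariance of $\Gamma'(a,a,a)$ under $a$ therefore gives $\Gamma'(a,a,b)=0$.
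\end{proof}

By Lemmas~\ref{lem criterion} and~\ref{lem pont} and Proposition~\ref{prop quadratic}, the element $\cc=\cc_{X^*}$ satisfies
\begin{equation}\label{eq cocycle}
d\cc=0.
\end{equation}
It is a combination of connected diagrams with five loops, three antisymmetric legs and two symmetric legs. Join the three antisymmetric legs to a new trivalent vertex, and attach the other two to an oriented line. The result is an element $\zeta$, of degree $8$, in the algebra $\mathcal A$ of chord diagrams on the line.

\subsection{Its value on $\mathfrak{sl}_N$}\label{ss value}

\begin{prop}\label{prop value}
For $N\ge3$, the weight system of a nontrivial irreducible representation of $\mathfrak{sl}_N$ is nonzero on $h^j\zeta$ for all $j\ge0$.
\end{prop}

\begin{proof}
Use the metric $\tr(pq)$, so that $h=2N$. Put
\[H(p,q,r,s)=\ip{[p,q]}{[r,s]},\qquad S(p,q,r,s)=\ip pr\ip qs-\ip ps\ip qr.\]
A curvature tensor is determined by its values at $(p,q,p,q)$. By \eqref{eq B},
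\[X(p,q,p,q)=\tfrac32B(p,p;q,q)+\tfrac h2W(p,p,q,q).\]
Now $W(x,x,x,x)=2N\tr x^4+6\ip xx^2$. Apply the last formula to each quartic, using $\sum e_iYe_i=\tr(Y)$ in $\mathfrak{gl}_N$. The quartic $\tr x^4$ gives $\frac N6H-S$, and $\ip xx^2$ gives $H-\frac h3S$. So $X=\lambda H+\mu S$, with $\lambda=\frac13N^2+6$ and $\mu=-6N$.

For this tensor, $D(p,q)v=\lambda[p,[q,v]]+\mu\big(\ip pvq-\ip pqv\big)$. Writing $n=N^2-1$, we obtain $\Gamma=(\frac h2\lambda-\mu)\ip{[p,q]}r$ and
\begin{align*}
Q(p,q,r,s)={}&\lambda^2\tr(\hat p\hat q\hat r\hat s)+2\lambda\mu\big(H(r,p,q,s)-h\ip pq\ip rs\big)\\
&+\mu^2\big(\ip ps\ip qr+(n-2)\ip pq\ip rs\big).
\end{align*}
Hence
\[X^-=\big(\tfrac h2\lambda^2-2\lambda\mu\big)H-\mu^2S,\qquad X^\#=-2\lambda\mu(2H+hS)+(n-3)\mu^2S,\]
and so $X^*=(n-3)\mu^2S$. For the tensor $S$, the operator $E+\frac12\alpha C$ is the scalar $-\ip ab$. Therefore
\[\cc=-36N^2(N^2-4)\ip ab\ip xx.\]
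The Cartan $3$-form has nonzero norm. So $h^j\zeta$ evaluates to a nonzero multiple of the quadratic Casimir.
\end{proof}

\section{The obstruction in characteristic zero}\label{sec sharp}

\subsection{Arrow diagrams}
Let $\Ar$ be the graded oriented circuit algebra of \emph{arrow diagrams} \cite{Pol}. It is generated by an arrow $r=r'\otimes r''$ of degree one joining two strands, subject to
\begin{equation}\label{eq 6T}
[r_{12},r_{13}]+[r_{12},r_{23}]+[r_{13},r_{23}]=0,\qquad r'r''=r''r'=0.
\end{equation}
Sending a chord to $t=r_{12}+r_{21}$ defines the \emph{averaging map} $\av\colon\mathcal A\to\Ar$.

We need to insert ends of arrows into the legs of a Jacobi diagram. Consider chord diagrams with labelled points on their strands, modulo the relations
\begin{equation}\label{eq inv}
[p_1+p_2,t_{12}]=0.
\end{equation}
Here $t_{12}$ is a chord, and $p_i$ is a labelled point or an end of another chord, placed next to its $i$th end. By \eqref{eq 6T}, these relations remain true in $\Ar$ when chords are averaged and ends of arrows are put at the labelled points.

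Take a Jacobi diagram whose legs are divided into \emph{inputs} and \emph{outputs}, with an output in each component. We give it a value with one strand per output and one labelled point per input (compare \cite{BN95,HV}). An edge joining two outputs is a chord, and an edge joining an input to an output is a labelled point. If there is a trivalent vertex, then some output is adjacent to one. Remove that output and that vertex, declare the other two half-edges to be outputs, evaluate, and take the commutator of the two new strands.

\begin{lem}\label{lem eval}
This value is well defined and respects AS and IHX.
\end{lem}

\begin{proof}
We use induction on the number of vertices. Two choices at different vertices can be performed in either order. Two choices at the same vertex give $\pm[t',Y]\otimes t''$ and $\mp t'\otimes[t'',Y]$, where $Y$ is an iterated commutator of points and ends of chords. These agree by \eqref{eq inv}.

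The AS relation is clear. For IHX, remove vertices other than the two involved, until one of the four ends of the relation is an output. Removing the two vertices from that output gives the Jacobi identity for commutators.
\end{proof}

Gluing a tree to the inputs corresponds to substituting the value of the tree for the labelled points, since its vertices may be removed last.

\begin{prop}\label{prop kernel}
$\av(h^j\zeta)=0$ for all $j\ge0$.
\end{prop}

\begin{proof}
The element $h^j\cc$ is also a cocycle, so it suffices to give the argument for $\cc$. Regard its antisymmetric legs as inputs, and concatenate its two output strands. Let $s=s'\otimes s''$ be a second arrow, and put
\[c_1=\cc([r',s'],r'',s''),\qquad c_2=\cc(r',[r'',s'],s''),\qquad c_3=\cc(r',s',[r'',s'']).\]
The first relation of \eqref{eq 6T} gives $c_1+c_2+c_3=0$.

By Lemma~\ref{lem eval}, we may evaluate \eqref{eq cocycle} on $(r',r'',s',s'')$. The terms containing $[r',r'']$ and $[s',s'']$ vanish by the second relation of \eqref{eq 6T}. The other four terms give $c_1+2c_2+c_3=0$. Hence $c_2=0$ and $c_1+c_3=0$.

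Finally, $\av(\zeta)$ is a multiple of $\cc([t',\bar t'],t'',\bar t'')$, where $t$ and $\bar t$ are the averages of $r$ and $s$. This expands to $c_1-2c_2+c_3=0$.
\end{proof}

\subsection{From diagrams to knots}
Proposition~\ref{prop kernel} rules out extensions of the same degree. To rule out those of higher degree, we extend the Kontsevich integral. Let $Z_K$ denote the unframed Kontsevich integral \cite{LM}, normalised to be $1$ on the trivial long knot. Write $P$ for the flip of two strands.

\begin{prop}\label{prop Z}
There is a morphism of circuit algebras $Z$, from $\vT$ to the completion of $\Ar$, that sends the positive crossing to $P(1+r+\cdots)$ and equals $\av\circ Z_K$ on classical long knots.
\end{prop}

\begin{proof}
Let $\mathcal S$ be the compact closed category of $\Ar$, whose objects are words in $V$ and $V^*$. Embed it, by the Yoneda functor, in the category $\mathcal E$ of graded linear presheaves. This is abelian and cocomplete, with a symmetric tensor product that preserves colimits. We allow morphisms of all non-negative degrees, complete by degree, and write identities in $\mathcal E$ using elements.

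\emph{A Lie bialgebra.} We use an infinitesimal form of the construction of \cite{FRT}. Let $\mathsf E=V\otimes V^*$, and let $\mathfrak f$ be the free Lie algebra on $\mathsf E^*$, placed in degree one. Let $L\in\mathfrak f\otimes\mathsf E$ be the tautological element. Since $\mathsf E^*$ is a Lie coalgebra, $\mathfrak f$ is a Lie bialgebra with $\delta L=[L',L'']$. Here primes indicate the two copies of $\mathfrak f$, and the commutator is taken in $\mathsf E$.

Let $\pi\colon\mathfrak f\to\mathsf E$ be the Lie morphism with $(\pi\otimes1)L=r$, and put
\[\mathcal R=[L_1,L_2]_{\mathfrak f}+[L_1+L_2,r_{12}]\ \in\ \mathfrak f\otimes\mathsf E\otimes\mathsf E.\]
Then $\pi(\mathcal R)=0$ by \eqref{eq 6T}. Each of the two summands of $\mathcal R$, and hence $\mathcal R$ itself, satisfies
\[\delta\mathcal R=[\mathcal R',L''_1+L''_2]+[L_1'+L_2',\mathcal R''].\]
So the quotient $\g$ of $\mathfrak f$ by the ideal generated by the coefficients of $\mathcal R$ is a Lie bialgebra. It acts on $V$ by $\pi$ and coacts by $L$.

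The Drinfeld--Yetter condition is $[g,L]_\g+[\pi(g),L]=(1\otimes\pi)\delta(g)$. For $g=L_2$ this is the equation $\mathcal R=0$. The same equation shows that $\mathsf E^*\to\g$ is an epimorphism. So $V$ is a Drinfeld--Yetter module, and hence so is every word in $V$ and $V^*$. The canonical infinitesimal braiding of these modules is $t$.

\emph{A monoidal functor.} We recall the following from \cite[Sections~3--5]{Sev}, where it is noted that the construction applies in abelian symmetric monoidal categories. A Drinfeld associator makes the Drinfeld--Yetter modules into a braided category, with braiding $\beta=Pe^{t/2}$. The module $\mathsf M=U\g$, with zero coaction on $1$, is a cocommutative coalgebra in it. The functor $\mathsf F$ of $\g$-coinvariants is a braided comonoidal functor to $\mathcal E$.

The functor $X\mapsto\mathsf F(\mathsf M\otimes X)\cong X$ is then strongly monoidal. We take its structure map $\mathsf J$ to be induced by $\sigma_2^{-1}(\Delta\otimes1\otimes1)$, where $\sigma_i$ is the braiding of factors $i$ and $i+1$. In first order $\mathsf J=1+\frac12r_{21}$. So the image of $\beta_{V,V}$ is $\mathsf JPe^{t/2}\mathsf J^{-1}=P(1+r+\cdots)$.

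Compose this functor with the Kontsevich functor on unframed oriented tangles \cite{LM}, and conjugate by the iterates of $\mathsf J$. The result is a strict monoidal functor $Z$ from classical tangles to the completion of $\mathcal S$. On long knots it equals $\av\circ Z_K$.

\emph{Cups and caps.} Let $c\colon1\to X\otimes Y$ be a cup, so that $\{X,Y\}=\{V,V^*\}$. Its image is induced by $g=\sigma_2^{-1}(\Delta\otimes c)$. Since $\mathsf F$ is braided and $\mathsf M$ is cocommutative, $P\circ Z(c)$ is induced by
\[\sigma_2\sigma_1\sigma_3\sigma_2\,g=\sigma_2(\Delta\otimes\beta c).\]
On $\mathsf F(\mathsf M\otimes X)\cong X$, the operator $t$ acts as an isolated arrow, up to sign, and this is zero by \eqref{eq 6T}. So we may compose with $\sigma_3^2$ without changing the induced map. By naturality, $\sigma_2\sigma_3^2\sigma_2$ fixes $\Delta\otimes\beta c$. Hence $P\circ Z(c)$ is induced by $\sigma_2^{-1}(\Delta\otimes\beta c)$. In other words, $P\circ Z(c)=Z(\beta c)$. By the first Reidemeister move, $\beta c$ is the cup with the opposite orientation.

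One cup and its matching cap form a duality between $V$ and $V^*$. After conjugating $Z$ by an automorphism of $V^*$, we may assume that this is the standard duality of $\mathcal S$. The conjugation does not affect upward crossings or long knots. The other cup is then standard by the previous paragraph, and the other cap by the zigzag identity.

It follows that the value of $Z$ on a classical tangle is obtained by contracting its values on the upward crossings, according to the Gauss diagram. Every oriented Reidemeister move is an equality of classical tangles. So the same contraction formula defines $Z$ on $\vT$.
\end{proof}

\begin{cor}\label{cor filtration}
If $\chi\in\Q[\vT]$ and $Z(\chi)$ vanishes in degrees at most $d$, then $\chi\in\Q\,\mathcal I^{d+1}$.
\end{cor}

\begin{proof}
Sending $r$ to the difference of a positive and a virtual crossing defines a surjection $\Ar\to\gr\Q[\vT]$ \cite{GPV,Pol}. Its composite with $\gr Z$ is the identity, so $\gr Z$ is injective. The claim follows by induction on $d$.
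\end{proof}

\begin{thm}\label{thm sharp}
Let $N\ge3$ and $n\ge8$, and let $j_n$ be the $n$th quantum coefficient of a nontrivial irreducible representation of $\mathfrak{sl}_N$. Then $j_n$ does not extend to a rational finite type invariant of long virtual knots. Moreover, for each $d$, there are only finitely many $m$ such that $j_n\bmod m$ has an extension of degree at most $d$.
\end{thm}

\begin{proof}
We may assume that $d\ge n$. By Kontsevich's theorem, there is a rational combination $\chi$ of classical knots such that $Z_K(\chi)$ agrees with $h^{n-8}\zeta$ in degrees at most $d$.

The invariant $j_n$ has Vassiliev degree at most $n$. On connected diagrams of degree $n$, its weight system is a nonzero multiple of that of the representation \cite{LM}. So $j_n(\chi)\neq0$ by Proposition~\ref{prop value}.

On the other hand, $Z(\chi)$ vanishes in degrees at most $d$ by Propositions~\ref{prop kernel} and~\ref{prop Z}. By Corollary~\ref{cor filtration}, after replacing $\chi$ by a nonzero multiple, we may assume that it has integer coefficients and lies in $\mathcal I^{d+1}$. Every invariant of degree at most $d$ then vanishes on $\chi$. So there is no rational extension of this degree, and an extension modulo $m$ of this degree can exist only if $m$ divides $j_n(\chi)$.
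\end{proof}

\begin{rmk}\label{rmk open}
Two questions remain. First, Theorem~\ref{thm extension} reduces the conjecture modulo $m$ to its rotational version, which we have proved only for quantum invariants. Since some weight systems do not come from semisimple Lie algebras \cite{Vog}, this does not cover all Vassiliev invariants. Second, the factor $N^2-4$ in Proposition~\ref{prop value} vanishes for $\mathfrak{sl}_2$. So the cocycle $\cc$ says nothing about the Jones polynomial, whose coefficients extend modulo every integer but may or may not extend over $\Z$.
\end{rmk}

\end{document}
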